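\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,top=2.5cm,bottom=2.5cm,right=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\sE}{\mathsf E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title[A M\"obius symmetry of Gaussian Multiplicative Chaos]{On the sphere, Gaussian Multiplicative Chaos has an exact M\"obius symmetry}
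\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be the Gaussian Multiplicative Chaos of the free field on the Riemann sphere, with any subcritical parameter $\gamma\in(0,2)$. Let $G$ be the Cauchy transform of a complex white noise with intensity $M$. We prove that, once its zero modes are given their Haar measure, $G$ is invariant in law under all M\"obius maps of its values. In particular $1/G$ is again the Cauchy transform of the white noise of a chaos, and subtracting $\frac4\gamma\log|G|$ from the free field gives another free field. This is the two-dimensional counterpart of a symmetry that, on the circle, comes from the exact match between chaos and Beta Ensembles found by Chhaibi and Najnudel.

We compute the joint law of three values of $G$, and we show that its marginals solve the Knizhnik--Zamolodchikov equations. Every level set of $G$ turns out to carry a copy of the chaos. Finally, for all $r\geq2$ we construct a random map from the sphere to the flag manifold of $\C^r$ whose law is invariant under $SL_r(\C)$. It is the free field form of the $SL_r(\C)/SU(r)$ Wess--Zumino--Witten model, whose non-abelian symmetry is thus realized pathwise.
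\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notation}
\begin{itemize}
\item $\widehat\C$ is the Riemann sphere, $d^2y$ is Lebesgue measure, and $B(z,s)$ is a disc. We put $k_z(y):=1/(z-y)$.
\item $\partial,\bar\partial$ are the Wirtinger derivatives. On $\C^n$ we write $\partial_j,\bar\partial_j$, and $(e_j)$ is the canonical basis. $\Conf_n\subset\C^n$ is the set of points with distinct coordinates.
\item $L^0$ is the space of measurable maps $\C\to\widehat\C$ modulo null sets, with local convergence in measure. For $G\in L^0$, the approximate limit $G^*(y)$ is the point $x\in\widehat\C$, when there is one, such that the average over $B(y,s)$ of the spherical distance from $G$ to $x$ tends to $0$ with $s$. If $g$ is a M\"obius map, then $(g\circ G)^*=g(G^*)$.
\item $A\ll B$ means $|A|\leq CB$. The constant may depend on $\gamma$, on the test functions, and on compact sets in which the points vary.
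\item $\P$ is a probability measure with expectation $\E$. Bold letters denote infinite measures.
\end{itemize}

\section{Introduction}

Our question is suggested by a consequence of the theory of orthogonal polynomials for the chaos on the circle. We begin with that consequence.

\subsection{The chaos on the circle and M\"obius maps}
Let $\mu$ be a probability measure on the unit circle, with Verblunsky coefficients $(\alpha_j)_{j\geq0}$ and reversed orthogonal polynomials $\Phi_n^*$. Its Cauchy transform is
$$C_\mu(z):=\int\frac{\zeta+z}{\zeta-z}\,\mu(d\zeta).$$
Killip and Nenciu \cite{KN04} showed that the Circular Beta Ensemble corresponds to independent, rotationally invariant $\alpha_j$, with $|\alpha_j|^2$ distributed as $\mathrm{Beta}(1,\beta(j+1)/2)$. Chhaibi and Najnudel \cite{CN19} proved that for these coefficients and $\beta\geq2$, the measure $\mu$ is a normalized Gaussian Multiplicative Chaos. For $\beta>2$ it is the chaos of the Gaussian field $-2\log|\Phi^*_\infty|$; see also \cite{LN24}.

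Multiplying all the $\alpha_j$ by a number of modulus one does not change their law, and it composes $C_\mu$ with a M\"obius map. For example, a change of sign replaces $C_\mu$ by $1/C_\mu$ and $\Phi^*_\infty$ by $C_\mu\Phi^*_\infty$ \cite[Section 3.2]{Sim05}. Thus \emph{the reciprocal of the Cauchy transform of the chaos is the Cauchy transform of another chaos}, and the two Gaussian fields differ by $2\log|C_\mu|$.

The chaos of the planar free field is the area measure of Liouville quantum gravity. Its orthogonal polynomials satisfy no Szeg\H{o} recurrence. However, the statement in italics does not mention polynomials.

\begin{question}\label{q}
Does the two-dimensional chaos have a symmetry of this kind?
\end{question}

\subsection{The Gaussian Multiplicative Chaos on the sphere}
Let $X$ be the centered Gaussian field on $\C$ with covariance
$$K(y,y'):=\log\frac{\sqrt{(1+|y|^2)(1+|y'|^2)}}{|y-y'|}\geq0 .$$
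This is the free field of the sphere plus an independent Gaussian constant. Modulo constants it is the whole-plane free field. We use the planar normalization, where the subcritical phase is $\gamma\in(0,2)$, and we fix such a $\gamma$.

Let $\rho$ be a smooth radial probability density supported in the unit disc. Write $\rho_\eps$ for its rescaling and $\phi_\eps:=\phi*\rho_\eps$. For a distribution $\phi$, set
$$M_\phi^\eps(dy):=\exp\Big(\gamma\phi_\eps(y)-\frac{\gamma^2}2\Var X_\eps(y)\Big)d^2y .$$
We denote by $M_\phi$ the vague limit of $M^\eps_\phi$, when it exists, along a fixed sequence $\eps\to0$ for which $M^\eps_X$ converges almost surely. We write $M:=M_X$. The following classical facts are all that we need about $M$.

\begin{thm}[see \cite{Kah85,DS11,RV14,B17,BP}]\label{thm:facts}\leavevmode
\begin{enumerate}
\item For continuous $f$ with compact support, $M_X^\eps(f)\to M(f)$ in $L^1$. The measure $M$ has no atom and charges every open set. The law of $(1+|y|^2)^{-2}M(dy)$ is invariant under the rotations of the sphere.
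\item For every real $p<4/\gamma^2$ and $s\leq1$, locally uniformly in $z$,
$$\E\,M(B(z,s))^p\ll_p s^{(2+\gamma^2/2)p-\gamma^2p^2/2}.$$
\item (Rooting.) For measurable $H\geq0$,
$$\E\int H(y,M)\,M(dy)=\int\E\,H(y,M^y)\,d^2y,\qquad M^y:=e^{\gamma^2K(y,\cdot)}M .$$
More generally, rooting $M$ at $y$ shifts any field jointly Gaussian with $X$ by $\gamma$ times its covariance with $X(y)$.
\end{enumerate}
\end{thm}

\subsection{The Cauchy transform of the chaos}
In the plane, the right object to transform is a ``square root'' of $M$. Conditionally on $X$, let $W$ be a complex white noise with intensity $M$. This means that $W(f)$ is linear in $f\in L^2(M)$, centered and Gaussian, with $\E[|W(f)|^2\mid X]=M(|f|^2)$ and $\E[W(f)^2\mid X]=0$. Define
\begin{equation}\label{eq:F}
F(z):=W(k_z)=\int\frac{W(dy)}{z-y}.
\end{equation}
For Lebesgue measure in place of $M$, the variance of $F(z)$ would diverge. For the chaos, $M(|k_z|^2)$ is almost surely finite at each fixed $z$ (Lemma \ref{lem:basic}), so $F$ is a random function. We expand $W$ in an orthonormal basis of $L^2(M)$ in order to get a jointly measurable version.

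Next we add the zero modes. The left Haar measure of the group of affine maps $x\mapsto w+\lambda x$ is
$$\mathrm h(dw,d\lambda):=|\lambda|^{-4}\,d^2w\,d^2\lambda .$$
We define $\bP$ as the image of $\mathrm h\otimes\P$, on $\mathcal D'(\C)\times L^0$, by
\begin{equation}\label{eq:P}
(\phi,G):=\Big(X+\frac2\gamma\log|\lambda|,\ w+\lambda F\Big).
\end{equation}
Thus $\phi$ is a free field and $\bar\partial G/\pi$ is a white noise with intensity $M_\phi$. The measure $\bP$ is $\sigma$-finite, as we shall see in Section \ref{sec:begin}. It is invariant under affine maps of $G$ by construction.

\section{Main result and consequences}

The answer to Question \ref{q} is positive in the whole subcritical phase.

\begin{thm}[Main Theorem]\label{thm:main}
Let $\gamma\in(0,2)$ and $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\C)$. Then $\log|cG+d|$ is locally integrable $\bP$-almost everywhere, and the map
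$$(\phi,G)\longmapsto g\cdot(\phi,G):=\Big(\phi-\frac4\gamma\log|cG+d|,\ \frac{aG+b}{cG+d}\Big)$$
preserves $\bP$.
\end{thm}

\begin{proof}[General structure of proof]
For $z\in\Conf_n$, let $p_z$ be the law of $(G(z_1),\dots,G(z_n))$ under $\bP$. We show that $p_z$ is annihilated by
$$L:=\sum_{j=1}^nx_j^2\partial_j ,$$
which generates the non-affine M\"obius maps. Integrating by parts twice in the white noise turns $p_z(L\Phi)$ into a double integral against $M\otimes M$. Integrating by parts once in the free field shows that this double integral is the integral of a total derivative. This proves that the law of $G$ is invariant.

We then recover $\phi$ from $G$, as a renormalized limit of $\frac2\gamma\log|G(\cdot+\eps)-G|$. The rule for $\phi$ follows from the way M\"obius maps act on differences.
\end{proof}

For $c\neq0$, the change of $\phi$ is not a Cameron--Martin shift. It depends on $\phi$ itself, and Corollary \ref{cor:levels} shows that it moves the chaos to a mutually singular measure.

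\subsection{The law of three values}
On the circle, the independence of the $\alpha_j$ gives the Fyodorov--Bouchaud law of the total mass \cite{CN19}. On the sphere, the symmetry gives the following exact law.

\begin{corollary}\label{cor:three}
Let $z\in\Conf_3$ and $F_j:=F(z_j)$. For measurable $f\geq0$,
$$\E\Big[|F_1-F_3|^2\,f\Big(\frac{F_1-F_2}{F_1-F_3}\Big)\Big]=\frac4{\gamma^2}\int_\C\frac{f(t)}{|t|^2|1-t|^2}\,d^2t .$$
Equivalently, $p_z$ has density $4\gamma^{-2}|(x_1-x_2)(x_2-x_3)(x_1-x_3)|^{-2}$.
\end{corollary}

\begin{proof}
The M\"obius group acts simply transitively on triples of distinct points of $\widehat\C$. The measure $p_z$ is invariant and locally finite (Section \ref{sec:begin}), so it has the stated density up to a constant factor. Change variables from $(w,\lambda)$ to $(x_1,x_3)$. This gives the first formula, with some constant $C$ in place of $4/\gamma^2$.

To find $C$, take $f\in C_c^\infty(\C\setminus\{0\})$ equal to $1$ near $1$. Put $t=(x_1-x_2)/(x_1-x_3)$ and $\Theta(x)=(\bar x_1-\bar x_3)f(t)$. Then $L\Theta=|x_1-x_3|^2\,t(1-t)\,\partial f(t)$, while $\bar\partial_j\Theta(e_j)$ equals $1,0,0$ for $j=1,2,3$. Lemma \ref{lem:ward} below gives
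$$\pi=\frac{\gamma^2}4\,C\int\frac{\partial f(t)}{\bar t\,(1-\bar t)}\,d^2t=\frac{\gamma^2}4\,C\pi .\qedhere$$
\end{proof}

\subsection{The Knizhnik--Zamolodchikov equations}
The marginals of $G$ satisfy a closed system, which plays the part of a Kolmogorov equation with a complex time. It is the system of \cite{KZ84}. The proof is in Section \ref{sec:ibp}.

\begin{thm}\label{thm:KZ}
Let $n\geq3$ and $\Phi\in C_c^\infty(\Conf_n)$. Then $z\mapsto p_z(\Phi)$ is smooth on $\Conf_n$, and
$$\frac{\partial}{\partial z_i}\,p_z(\Phi)=\frac{\gamma^2}4\sum_{j\neq i}\frac{p_z\big((x_i-x_j)^2\partial_i\partial_j\Phi\big)}{z_i-z_j},\qquad1\leq i\leq n .$$
\end{thm}

\begin{corollary}
For any two M\"obius maps $g$ and $g'$, the maps $g\circ G\circ g'$ and $G$ have the same law under $\bP$.
\end{corollary}

\begin{proof}
With $\Phi_i=\partial_i\Phi$, we have
$$\sum_{j\neq i}(x_i-x_j)^2\partial_i\partial_j\Phi=L\Phi_i-2\sum_jx_j\partial_j(x_i\Phi_i)+\sum_j\partial_j(x_i^2\Phi_i).$$
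The right side has zero integral for $p_z$, by the Main Theorem. Theorem \ref{thm:KZ} then gives $\sum_iz_i^l\,\partial_{z_i}p_z(\Phi)=0$ for $l=0,1,2$, and the conjugate equations hold too. So $p_z$ is constant on the M\"obius orbits in $\Conf_n$, which are connected. The marginals determine the law, by Step 3 of Section \ref{sec:begin}.
\end{proof}

\subsection{The level sets}
For $x\in\C$, the field $\phi_x:=\phi-\frac4\gamma\log|G-x|$ is a free field in the sense of the Main Theorem. It therefore has a chaos. These measures are the planar analogues of the Alexandrov measures of the circle.

\begin{corollary}\label{cor:levels}
Fix $x\in\C$. Then, $\bP$-almost everywhere, $M_\phi$ is carried by $\{G^*=\infty\}$ and $M_{\phi_x}$ is carried by $\{G^*=x\}$.
\end{corollary}

\begin{proof}
Root $M$ at $y$. By the first bound of Lemma \ref{lem:root}, the expectation of $|F(z)|^{-1}$ is then $\ll|z-y|^{\gamma^2/8}$. Average over $z\in B(y,2^{-l})$ and apply the Borel--Cantelli lemma. This gives $F^*(y)=\infty$, which is the first claim. The second follows from the Main Theorem for the map $G\mapsto-1/(G-x)$.
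\end{proof}

\subsection{The symmetry in higher rank}
Let $r\geq2$, and let $A$ be the Cartan matrix of $SL_r$. So $A_{\alpha\alpha}=2$, $A_{\alpha,\alpha\pm1}=-1$, and the other entries vanish. Let $X=(X_1,\dots,X_{r-1})$ be centered Gaussian with covariance $\frac12A_{\alpha\nu}K$, as in Toda theory \cite{CRV23}. Conditionally on $X$, let $W_\alpha$ be independent complex white noises with intensities $M_\alpha:=M_{X_\alpha}$. Define an upper unitriangular matrix $\Gamma(z)$ by the multiple Wiener integrals
\begin{equation}\label{eq:Gamma}
\Gamma_{pq}(z):=\int\frac{W_p(dy_p)\cdots W_{q-1}(dy_{q-1})}{(z-y_{q-1})(y_{q-1}-y_{q-2})\cdots(y_{p+1}-y_p)},\qquad p<q .
\end{equation}
Lemma \ref{lem:chain} shows that they exist. The spans of the last columns of $\Gamma(z)$ form a flag in $\C^r$, and $SL_r(\C)$ acts on flags. In coordinates, write the Gauss decomposition
$$g\,\Gamma(z)=\Gamma'(z)\,\diag(t_1(z),\dots,t_r(z))\,n(z),$$
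with $\Gamma'$ upper and $n$ lower unitriangular, and set
\begin{equation}\label{eq:action}
g\cdot(\phi,\Gamma):=\Big(\big(\phi_\alpha+\tfrac2\gamma\log|t_\alpha/t_{\alpha+1}|\big)_{1\leq\alpha<r},\ \Gamma'\Big).
\end{equation}
Let $\bP_r$ be the law of $\mathsf b\cdot(X,\Gamma)$, where $\mathsf b$ is distributed according to the left Haar measure of the upper triangular subgroup of $SL_r(\C)$. Up to a constant factor, $\bP_2=\bP$.

\begin{thm}\label{thm:rank}
Let $r\geq2$ and $\gamma\in(0,2)$. The measure $\bP_r$ is $\sigma$-finite. For every $g\in SL_r(\C)$, the map \eqref{eq:action} is defined $\bP_r$-almost everywhere and preserves $\bP_r$.
\end{thm}

In particular, the reflections of the Weyl group act on the Toda field by $\phi_\nu\mapsto\phi_\nu-\frac2\gamma A_{\alpha\nu}\log|\Gamma_{\alpha,\alpha+1}|$. They lift to measure-preserving maps that satisfy the braid relations.

\subsection{Further remarks}

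\paragraph{\it On Wess--Zumino--Witten models:}
The measure $\bP$ is not new. It is the path integral of the $\mathbb H^3=SL_2(\C)/SU(2)$ model at level $2+4/\gamma^2$, in the form given by Gaw\k{e}dzki and Kupiainen \cite{GK89,Gaw91}. The closest earlier work is that of Guillarmou, Kupiainen and Rhodes \cite{GKR25}. They constructed this path integral rigorously on closed surfaces, and proved the correspondence of Ribault and Teschner \cite{RT05} with Liouville theory.

The construction singles out a boundary point of $\mathbb H^3$, so only the affine group visibly preserves it. Invariance under the whole group is expected in physics, because the classical action has it. Differential equations for Fourier-transformed correlation functions can be approached through \cite{RT05} and the BPZ equations of \cite{KRV19}. We know of no earlier proof of the symmetry at the level of the random fields, and of no probabilistic construction for $r\geq3$. A different non-abelian chaos, on the circle, is studied in \cite{Bav26}.

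\paragraph{\it On the ideas of the proof:}
In the free field realizations of affine Lie algebras \cite{Wak86,FF90}, screening currents commute with the algebra up to total derivatives. Proposition \ref{prop:ibp} is a probabilistic form of this fact, and \eqref{eq:Gamma} uses one noise for each screening current. Gaussian integration by parts was used for the Ward identities of Liouville theory in \cite{KRV19}. Our recovery of $\phi$ from $G$ is in the spirit of \cite{BSS23}. For Brownian motion, adding the logarithm of an exponential functional is the transform of Matsumoto and Yor \cite{MY01}, whose higher rank theory is developed in \cite{BBO05,Chh13}.

\paragraph{\it On what is left open:}
We do not obtain independent coordinates for the planar chaos, as the Verblunsky coefficients are on the circle. We do not treat $\gamma\geq2$, other surfaces, or groups other than $SL_r$.

\subsection{Structure of the paper}
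Section \ref{sec:begin} derives the Main Theorem from two lemmas. Section \ref{sec:est} contains the estimates on the chaos. Section \ref{sec:ibp} proves the first lemma and Theorem \ref{thm:KZ}, and Section \ref{sec:conclude} proves the second lemma. Section \ref{sec:rank} is devoted to Theorem \ref{thm:rank}.

\section{Beginning of the proof of the Main Theorem}\label{sec:begin}

Fix $n\geq3$ and $z\in\Conf_n$, and write $F(z)=(F(z_j))_{j\leq n}$. The functions $k_{z_j}$ are linearly independent in $L^2(M)$. So, given $X$, the vector $F(z)$ is a nondegenerate Gaussian vector. It follows that $p_z$ is absolutely continuous.

Let $\Delta\subset\C^n$ be the line of constant vectors, and put $\delta(x):=\min_{i\neq j}|x_i-x_j|$. Let $\Hc$ be the space of functions $\Theta$ on $\C^n$ that are smooth off $\Delta$ and satisfy
$$\Theta(w+\lambda x)=\bar\lambda\,\Theta(x),\qquad w,\lambda\in\C .$$
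The first of our two lemmas is proved in Section \ref{sec:ibp}.

\begin{lemma}\label{lem:ward}
We have $\E\,\delta(F(z))^2\ll1$, locally uniformly in $z\in\Conf_n$. If $\Theta\in\Hc$ satisfies $L\Theta\ll\delta^2$, then
$$\frac{\gamma^2}4\,\E\big[L\Theta(F(z))\big]=\pi\sum_{j=1}^n\bar\partial_j\Theta(e_j).$$
\end{lemma}

\subsection*{Step 1: infinitesimal invariance}
For $\Phi\in C_c^\infty(\Conf_n)$, define
$$\Psi_\Phi(x):=\int\Phi(w+\lambda x)\,\mathrm h(dw,d\lambda),\qquad\Theta_\Phi(x):=\int\lambda\,\Phi(w+\lambda x)\,\mathrm h(dw,d\lambda).$$
Both functions are smooth off $\Delta$. Both vanish when $\delta(x)/\max|x_i-x_j|$ is below a positive constant depending on $\Phi$. A change of variables shows that $\Psi_\Phi(w+\lambda x)=|\lambda|^2\Psi_\Phi(x)$ and $\Theta_\Phi\in\Hc$. Hence $\Psi_\Phi\ll\delta^2$, and Lemma \ref{lem:ward} shows that
$$p_z(\Phi)=\E\,\Psi_\Phi(F(z))$$
is finite. So $p_z$ is locally finite on $\Conf_n$.

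Expanding the squares in $L$ gives
$$(L\Phi)(w+\lambda x)=\lambda\,L_x[\Phi(w+\lambda x)]+(w^2\partial_w+2w\lambda\partial_\lambda)[\Phi(w+\lambda x)].$$
The vector field $w^2\partial_w+2w\lambda\partial_\lambda$ is divergence free for $\mathrm h$. Therefore $\Psi_{L\Phi}=L\Theta_\Phi$. Since $n\geq3$, the function $\Theta_\Phi$ vanishes near each $e_j$. Lemma \ref{lem:ward} now yields
\begin{equation}\label{eq:inf}
p_z(L\Phi)=0 .
\end{equation}
By conjugation, $p_z(\bar L\Phi)=0$ as well.

\subsection*{Step 2: invariance of the marginals}
For $t\in\C$, let $g_t(x)=x/(1-tx)$ act on each coordinate. Fix $t$. Let $\Omega$ be the open set of $x\in\Conf_n$ such that $1+stx_j\neq0$ for all $j$ and all $s\in[0,1]$. If $\Phi\in C_c^\infty(\Omega)$, then $\Phi\circ g_{st}\in C_c^\infty(\Conf_n)$ for $s\in[0,1]$. Its derivative in $s$ is $(tL+\bar t\bar L)(\Phi\circ g_{st})$. By \eqref{eq:inf}, the measures $(g_t)_*p_z$ and $p_z$ agree on $\Omega$. Both are absolutely continuous, and $\Omega$ has full Lebesgue measure, so they are equal.

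The maps $g_t$ and the affine maps generate the M\"obius group. Thus $p_z$ is M\"obius invariant.

\subsection*{Step 3: invariance of the law of $G$}
Take a nonnegative $\Phi\in C_c^\infty(\Conf_3)$ and a compact set $D\subset\Conf_3$, and put
$$\varpi(G):=\int_D\Phi(G(z_1),G(z_2),G(z_3))\,d^2z_1d^2z_2d^2z_3 .$$
This weight is $\bP$-integrable by Step 1. Countably many such weights can be chosen so that, almost everywhere, one of them is positive. In particular $\bP$ is $\sigma$-finite.

Multiply the laws of $G$ and of $g\circ G$ by $\varpi$. We get two finite measures on $L^0$. By Step 2 and Fubini's theorem, they give the same joint moments to the bounded variables $\int\psi(z,G(z))\,d^2z$, where $\psi\in C_c(\C\times\widehat\C)$. These variables generate the Borel $\sigma$-field of $L^0$. So the two measures are equal, and $g\circ G$ has the law of $G$.

\subsection*{Step 4: the field}
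For $f\in C_c^\infty(\C)$, put
$$R_\eps(G,f):=\int f(z)\log|G(z+\eps)-G(z)|\,d^2z,\qquad c_\eps(f):=\E R_\eps(F,f).$$
The second lemma is proved in Section \ref{sec:conclude}.

\begin{lemma}\label{lem:recover}
As $\eps\to0$, we have $R_\eps(F,f)-c_\eps(f)\to\frac\gamma2(X,f)$ in $L^2(\P)$.
\end{lemma}

Choose a sequence $\eps\to0$ along which this convergence is almost sure for a countable dense set of functions $f$. When it exists, let $\mathcal R(G)$ be the distribution whose value at these $f$ is $\frac2\gamma\lim(R_\eps(G,f)-c_\eps(f))$. By \eqref{eq:P}, we have $\phi=\mathcal R(G)$ almost everywhere.

The function $U:=\log|cG+d|$ is locally integrable by Lemma \ref{lem:basic}, and
$$\log|g(G(z+\eps))-g(G(z))|=\log|G(z+\eps)-G(z)|-U(z+\eps)-U(z).$$
Translations are continuous in $L^1_{loc}$, so $\mathcal R(g\circ G)=\phi-\frac4\gamma U$. Thus $g\cdot(\phi,G)=(\mathcal R(g\circ G),g\circ G)$. By Step 3, this pair has law $\bP$. The Main Theorem is proved, subject to the two lemmas.

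\section{Some useful estimates}\label{sec:est}

Given $X$, the variances of $F(z)$ and of $F(z)-F(z')$ are
$$V(z):=M(|k_z|^2),\qquad V(z,z'):=\int\frac{|z-z'|^2}{|z-y|^2|z'-y|^2}\,M(dy).$$

\begin{lemma}\label{lem:basic}
Locally uniformly in $z,z',x\in\C$,
\begin{equation}\label{eq:basic}
\E V(z)^{1/2}\ll1,\qquad\E V(z,z')^{1/2}\ll|z-z'|^{\gamma^2/8},\qquad\E\log^2|F(z)-x|\ll1 .
\end{equation}
For each $z$, we have $F^*(z)=F(z)$ almost surely. These statements remain true, uniformly, if $M$ is multiplied by a deterministic function with values in $[0,1]$ that is bounded below on a fixed disc. Moreover, for small $p>0$,
\begin{equation}\label{eq:singular}
\E\Big(\int_{B(z,1)}|y-z|^{-\gamma^2}M(dy)\Big)^p\ll1 .
\end{equation}
\end{lemma}

\begin{proof}
Theorem \ref{thm:facts}(2) gives
$$\E\big(s^{-2}M(B(z,s))\big)^{1/2}\ll s^{\gamma^2/8},\qquad\E\big(s^{-\gamma^2}M(B(z,s))\big)^p\ll s^{p(2-\gamma^2(1+p)/2)} .$$
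The last exponent is positive for small $p$. We sum over dyadic $s$ by subadditivity, and treat the neighborhood of infinity with the rotation $y\mapsto1/y$. This proves \eqref{eq:singular} and the bound on $V(z)$.

Let $s_0=|z-z'|$. The kernel of $V(z,z')$ is $\ll|y-z|^{-2}+|y-z'|^{-2}$ on $B(z,2s_0)$, and $\ll s_0^2|y-z|^{-4}$ outside. The same summation gives the second bound.

For any fixed disc $B_0$ we have $V(z)\gg M(B_0)$, and $M(B_0)$ has negative moments. So $\log V(z)$ is bounded in $L^2$. The third bound follows, since $F(z)$ is conditionally Gaussian with variance $V(z)$.

Finally $\E|F(z')-F(z)|\ll|z-z'|^{\gamma^2/8}$. Averaging over $z'\in B(z,2^{-l})$ and using the Borel--Cantelli lemma gives $F^*(z)=F(z)$.

Multiplying $M$ by a function as in the statement decreases the variances and keeps the lower bound on $V(z)$. So the proof still applies.
\end{proof}

The next lemma says that rooting the chaos near $z_j$ makes $F(z_j)$ large compared with the other values.

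\begin{lemma}\label{lem:root}
Let $n\geq3$ and $z\in\Conf_n$. Let $y$ be at a small distance $s$ from $z_j$. Put $B:=B(z_j+6s,s)$ and $\Lambda:=s^{-2}M^y(B)$. Then $\E\Lambda^{-1/2}\ll s^{\gamma^2/8}$. There are $\kappa,\kappa'>0$ such that, outside an event of probability $O(s^{\kappa'})$,
\begin{equation}\label{eq:root}
\Lambda\geq s^{-2\kappa}\qquad\text{and}\qquad M^y(|k_{z_i}-k_{z_l}|^2)\leq s^{-\kappa}\quad\text{for all }i,l\neq j .
\end{equation}
Furthermore $\E\min_{i\neq l}V(z_i,z_l)\ll1$. All the bounds are locally uniform in $z$.
\end{lemma}

\begin{proof}
On $B$ we have $e^{\gamma^2K(y,\cdot)}\geq(8s)^{-\gamma^2}$. The first bound is then Theorem \ref{thm:facts}(2) with $p=-1/2$.

For $i,l\neq j$, the function $|k_{z_i}-k_{z_l}|^2$ is bounded near $y$, and $K(y,\cdot)$ is bounded away from $y$. By \eqref{eq:basic} and \eqref{eq:singular}, the variable $M^y(|k_{z_i}-k_{z_l}|^2)$ has a bounded moment of small positive order. Markov's inequality gives \eqref{eq:root}.

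For the last claim, rooting gives
$$\E\min_{i\neq l}V(z_i,z_l)\leq\sum_{i<j}\int\frac{|z_i-z_j|^2}{|z_i-y|^2|z_j-y|^2}\,\P(\mathcal E_{ij}^y)\,d^2y .$$
Here $\mathcal E_{ij}^y$ is the event that the pair $\{i,j\}$ attains the minimum when $M$ is replaced by $M^y$. Suppose that $y$ is at distance $s$ from $z_j$. Then $M^y(|k_{z_i}-k_{z_j}|^2)\gg\Lambda$. Since $n\geq3$, some pair does not contain $j$. So \eqref{eq:root} gives $\P(\mathcal E^y_{ij})\ll s^{\kappa'}$. The same holds near $z_i$, and the integral converges.
\end{proof}

\section{An integration by parts formula}\label{sec:ibp}

Fix $n\geq3$ and $z\in\Conf_n$. Write $k_j:=k_{z_j}$ and
$$D_y:=\sum_jk_j(y)\,\partial_j,\qquad\bar D_y:=\sum_j\overline{k_j(y)}\,\bar\partial_j .$$
Let $m$ be a measure with infinite support such that $k_j\in L^2(m)$ for all $j$. Let $W_m$ be a complex white noise with intensity $m$. We write $\langle\cdot\rangle_m$ for the expectation over $W_m$, functions on $\C^n$ being evaluated at $x=(W_m(k_j))_j$. The covariance matrix $\Sigma_{ij}=m(k_i\bar k_j)$ of $x$ is invertible.

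For a symmetric kernel $u\in L^2(m\otimes m)$, let $I(u)$ be the double Wiener integral. It is linear in $u$, and
$$I(f\otimes f)=W_m(f)^2,\qquad\langle|I(u)|^2\rangle_m=2\iint|u|^2\,dm\,dm .$$
We use two Gaussian identities:
\begin{align}
\frac d{dt}\langle H\rangle_{m+t\nu}\Big|_{t=0}&=\int\langle D_y\bar D_yH\rangle_m\,\nu(dy),\label{eq:heat}\\
\langle I(u)H\rangle_m&=\iint u(y,y')\,\langle\bar D_y\bar D_{y'}H\rangle_m\,m(dy)\,m(dy').\label{eq:dual}
\end{align}
The first is the heat equation $\partial\langle H\rangle/\partial\Sigma_{ij}=\langle\partial_i\bar\partial_jH\rangle$. For $u=f\otimes f$, the second is a double integration by parts, with no contraction between the two factors because $\langle W_m(f)^2\rangle_m=0$. It extends to all $u$ by density.

Let $\Theta\in\Hc$. By homogeneity, its derivatives of order $l$ are $\ll\mathrm{dist}(x,\Delta)^{1-l}$. The line $\Delta$ has real codimension at least $4$. So the derivatives of order at most $3$ are locally integrable and coincide with the weak derivatives. Therefore \eqref{eq:heat} and \eqref{eq:dual} apply to the first derivatives of $\Theta$. These first derivatives are bounded, and $\bar\partial_j\Theta$ is invariant under affine maps.

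\subsection{The formula with a cutoff}
Let $\chi\in C_c^\infty(\C\setminus\{z_1,\dots,z_n\})$ be nonzero, with values in $[0,1]$. Put
$$\sE[H]:=\E\langle H\rangle_{\chi M},\qquad\sE_y[H]:=\E\langle H\rangle_{\chi M^y}.$$

\begin{proposition}\label{prop:ibp}
For $\Theta\in\Hc$ and $1\leq i\leq n$,
\begin{align}
\int\partial\chi(y)\,\sE_y[\bar D_y\Theta]\,d^2y&=-\frac{\gamma^2}4\,\sE[L\Theta],\label{eq:ibp1}\\
\int\partial(\chi k_i)(y)\,\sE_y[\bar D_y\Theta]\,d^2y&=\frac{\gamma^2}4\sum_{j\neq i}\frac{\sE[(x_i-x_j)^2\partial_j\Theta]}{z_j-z_i}.\label{eq:ibp2}
\end{align}
\end{proposition}

\begin{proof}
Let $\omega$ be $1$ or $k_i$. We first work with $m:=\chi M_X^\eps$. The covariance of $X_\eps$ has the form
$$K_\eps(y,y')=\ell_\eps(y-y')+v_\eps(y)+v_\eps(y'),\qquad\partial\ell_\eps(\zeta)=-\frac{\theta_\eps(\zeta)}{2\zeta}.$$
By Newton's theorem, $\theta_\eps(\zeta)$ is the mass that $\rho_\eps*\rho_\eps$ gives to $B(0,|\zeta|)$. It is radial, lies in $[0,1]$, and equals $1$ for $|\zeta|\geq2\eps$.

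Put $m^y:=e^{\gamma^2K_\eps(y,\cdot)}m$ and $a_j(y):=\E\langle\bar\partial_j\Theta\rangle_{m^y}$. Since $\bar\partial_j\Theta$ is invariant under dilations, multiplying $m^y$ by a constant does not change $a_j$. So the term $v_\eps(y)$ does not contribute to the derivative of $a_j$, and \eqref{eq:heat} gives
$$\partial a_j(y)=-\frac{\gamma^2}2\,\E\int\frac{\theta_\eps(y-y')}{y-y'}\,\langle D_{y'}\bar D_{y'}\bar\partial_j\Theta\rangle_{m^y}\,m^y(dy').$$
Differentiation under $\E$ is allowed. Indeed, the density of $m$ lies between constant multiples of $\chi e^{\pm\gamma\sup|X_\eps|}$, the supremum being over the support of $\chi$. So $\Sigma$ and $\Sigma^{-1}$ have all moments.

Multiply by $\chi\omega\bar k_j$, sum over $j$, and integrate in $y$. The function $\bar k_j$ is antiholomorphic on the support of $\chi$. We integrate by parts on the left and undo the rooting on both sides. The result is
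\begin{multline}\label{eq:pre}
\E\int\partial(\chi\omega)(y)\,\langle\bar D_y\Theta\rangle_m\,M^\eps_X(dy)\\
=\frac{\gamma^2}2\,\E\iint\frac{\omega(y)\,\theta_\eps(y-y')}{y-y'}\,\langle D_{y'}\bar D_{y'}\bar D_y\Theta\rangle_m\,m(dy)\,m(dy').
\end{multline}
We symmetrize in $(y,y')$ and apply \eqref{eq:dual}. The right side becomes
$$\frac{\gamma^2}4\sum_j\E\langle I(\theta_\eps u_j)\,\partial_j\Theta\rangle_m,\qquad u_j(y,y'):=\frac{\omega(y)k_j(y')-\omega(y')k_j(y)}{y-y'},$$
where $\theta_\eps$ stands for $\theta_\eps(y-y')$. The pole on the diagonal has disappeared:
\begin{itemize}
\item If $\omega=1$, then $u_j=-k_j\otimes k_j$, so $I(u_j)=-x_j^2$.
\item If $\omega=k_i$, then $u_i=0$. For $j\neq i$ we have $u_j=(k_i-k_j)^{\otimes2}/(z_j-z_i)$, so $I(u_j)=(x_i-x_j)^2/(z_j-z_i)$.
\end{itemize}

Now let $\eps\to0$. The functions $u_j$ and $\partial_j\Theta$ are bounded where they are used. So replacing $\theta_\eps$ by $1$ costs at most a constant times
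$$\E\Big(\iint_{|y-y'|\leq2\eps}m(dy)\,m(dy')\Big)^{1/2}.$$
The variable under $\E$ is at most $m(\C)$, which is uniformly integrable. It tends to $0$ in probability because $M$ has no atom. Hence this error vanishes in the limit.

The remaining term $\langle I(u_j)\partial_j\Theta\rangle_m$ is a continuous function of the invertible matrix $\Sigma$, and it is $\ll m(\C)$. So it converges in $L^1$ to its value at $\chi M$. On the left of \eqref{eq:pre}, the variables $\langle\bar\partial_j\Theta\rangle_m$ are bounded and converge in probability, and $M_X^\eps$ converges in $L^1$. Rooting the limit gives \eqref{eq:ibp1} and \eqref{eq:ibp2}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:ward}}
For every $m\leq M$ we have $\langle\delta^2\rangle_m\leq\min_{i\neq j}V(z_i,z_j)$. This is integrable by Lemma \ref{lem:root}, which proves the first claim.

Let $\eta$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $N$, take
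$$\chi(y):=\eta(|y|/N)\prod_j\big(1-\eta(N|y-z_j|)\big).$$
Let $H$ be continuous with $H\ll\delta^2$. As $N\to\infty$, the covariance matrix of $\chi M$ tends to that of $M$. By dominated convergence,
\begin{equation}\label{eq:dom}
\sE[H]\longrightarrow\E\,H(F(z)).
\end{equation}

The function $\partial\chi$ is supported in the annuli $\mathcal A_j:=\{1/N\leq|y-z_j|\leq2/N\}$ and $\mathcal A_\infty:=\{N\leq|y|\leq2N\}$. Let $y\in\mathcal A_j$. Then $\chi=1$ on the disc $B$ of Lemma \ref{lem:root}. Under $\sE_y$, for $i,l\neq j$, the conditional variance of $x_j-x_i$ is $\gg\Lambda$. That of $x_i-x_l$ is at most $M^y(|k_i-k_l|^2)$. By \eqref{eq:root}, the class of $x$ modulo affine maps tends to the class of $e_j$ in probability.

The quotient of $\C^n\setminus\Delta$ by affine maps is compact. So, for every affine invariant $H$ that is continuous off $\Delta$,
\begin{equation}\label{eq:boundary}
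\sup_{y\in\mathcal A_j}\big|\sE_y[H]-H(e_j)\big|\longrightarrow0 .
\end{equation}

We can now pass to the limit on the left of \eqref{eq:ibp1}. On $\mathcal A_j$,
$$\int|\partial\chi|\ll\frac1N,\qquad\int|\partial\chi|\,|k_j|\ll1,\qquad\int\partial\chi\,\bar k_j=-\pi .$$
By \eqref{eq:boundary}, this annulus contributes $-\pi\bar\partial_j\Theta(e_j)+o(1)$. Since $\sum_j\bar\partial_j\Theta=0$, we have $\bar D_y\Theta\ll N^{-2}$ on $\mathcal A_\infty$. So that annulus contributes $O(1/N)$. Together with \eqref{eq:dom} for $H=L\Theta$, this proves the lemma. \qed

\subsection{Proof of Theorem \ref{thm:KZ}}
Let $\Psi=\Psi_\Phi$. Then $\partial_i\Psi\in\Hc$. The functions $\partial_l\bar\partial_j\Psi$ are affine invariant, and they vanish near $e_1,\dots,e_n$.

We keep the cutoff $\chi$ above, which moves with $z$, and we differentiate $\sE[\Psi]$ through the covariance matrix. We have $\partial_{z_i}k_i=-k_i^2$. Also $\partial_{z_i}\chi=-\partial\chi$ on $\mathcal A_i$, and $\partial_{z_i}\chi=0$ elsewhere. The heat equation and rooting give
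$$\partial_{z_i}\sE[\Psi]=-\int\chi k_i^2\,\sE_y[\bar D_y\partial_i\Psi]\,d^2y-\int_{\mathcal A_i}\partial\chi\,\sE_y[D_y\bar D_y\Psi]\,d^2y .$$
Apply \eqref{eq:ibp2} to $\Theta=\partial_i\Psi$, noting that $\partial(\chi k_i)=k_i\partial\chi+\chi k_i^2$. We obtain
\begin{multline*}
\partial_{z_i}\sE[\Psi]-\frac{\gamma^2}4\sum_{j\neq i}\frac{\sE[(x_i-x_j)^2\partial_i\partial_j\Psi]}{z_i-z_j}\\
=\int_{\C\setminus\mathcal A_i}k_i\,\partial\chi\,\sE_y[\bar D_y\partial_i\Psi]\,d^2y-\sum_{j\neq i}\int_{\mathcal A_i}k_j\,\partial\chi\,\sE_y[\bar D_y\partial_j\Psi]\,d^2y .
\end{multline*}
The terms containing $|k_i|^2$ on $\mathcal A_i$ have cancelled. Every remaining kernel has bounded integral on the annuli $\mathcal A_l$, and $\mathcal A_\infty$ contributes $O(N^{-2})$. By \eqref{eq:boundary}, the right side tends to $0$, locally uniformly in $z$.

The operator $(x_i-x_j)^2\partial_i\partial_j$ commutes with affine maps, hence with $\Phi\mapsto\Psi_\Phi$. So the terms of the sum on the left are locally bounded and converge by \eqref{eq:dom}. Conjugation gives the same conclusions for the derivatives in $\bar z_i$.

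The functions $z\mapsto\sE[\Psi]$ are therefore locally equi-Lipschitz, and their limit $p_z(\Phi)$ is continuous. It satisfies the stated equations and their conjugates in the weak sense. The right sides are of the same form as $p_z(\Phi)$, so smoothness follows by iteration. \qed

\section{Concluding the proof of the Main Theorem}\label{sec:conclude}

\begin{proof}[Proof of Lemma \ref{lem:recover}]
Let $\mu_\phi:=\lim_{s\to0}s^{\gamma^2/2}e^{\gamma\phi_s(y)}d^2y$ be the chaos in the flat normalization. Then $M=C\sigma\mu_X$, where $\sigma(y):=(1+|y|^2)^{-\gamma^2/2}\leq1$ and $C$ is a constant.

Put $X^{z,\eps}:=X(z+\eps\,\cdot)-X_\eps(z)$. Its law does not depend on $(z,\eps)$, since $X$ modulo constants is invariant under translations and dilations. A change of variables gives
$$V(z,z+\eps)=C\eps^{\gamma^2/2}e^{\gamma X_\eps(z)}J_\eps(z),\qquad J_\eps(z):=\int\frac{\sigma(z+\eps\zeta)}{|\zeta|^2|1-\zeta|^2}\,\mu_{X^{z,\eps}}(d\zeta).$$
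Hence
\begin{equation}\label{eq:split}
\log|F(z+\eps)-F(z)|=\tfrac\gamma2X_\eps(z)+\tfrac12\log J_\eps(z)+\log|Z_\eps(z)|+\text{a constant depending on }\eps ,
\end{equation}
where, given $X$, each $Z_\eps(z)$ is a standard complex Gaussian variable. We have $(X_\eps,f)\to(X,f)$ in $L^2$. It suffices to show that each of the next two terms is bounded in $L^2$, and that its covariance at two points $z\neq z'$ tends to $0$. Dominated convergence then shows that their integrals against $f$ have vanishing variance.

For $2\leq T\leq\infty$, let
$$J^T_\eps(z):=\int_{|\zeta|\leq T}|\zeta|^{-2}|1-\zeta|^{-2}\,\mu_{X^{z,\eps}}(d\zeta).$$
The joint law of these variables does not depend on $(z,\eps)$. The variable $J^\infty_\eps(z)$ has a moment of small positive order. This follows from \eqref{eq:basic} near $0$ and $1$. Near infinity it follows from \eqref{eq:singular}, after the change $\zeta\mapsto1/\zeta$. The variable $J^2_\eps(z)$ has negative moments. Since $J^2_\eps\ll J_\eps\leq J_\eps^\infty$, the variable $\log J_\eps(z)$ is bounded in every $L^p$. By dominated convergence,
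\begin{equation}\label{eq:local}
\lim_{T\to\infty}\ \limsup_{\eps\to0}\ \big\|\log J_\eps(z)-\log\big(\sigma(z)J^T_\eps(z)\big)\big\|_{L^2}=0 .
\end{equation}

Fix disjoint discs around $z$ and $z'$. By the Markov property, $X=X^1+X^2+h$ with independent summands. Here $X^1$ and $X^2$ are Dirichlet free fields in the two discs, and $h$ is harmonic in both. Replacing $X$ by $X^1$ changes $\log J_\eps^T(z)$ by at most $\gamma$ times the oscillation of $h$ on $B(z,T\eps)$. This tends to $0$ in $L^2$. The same holds at $z'$ with $X^2$. With \eqref{eq:local}, we conclude that the covariance of $\log J_\eps(z)$ and $\log J_\eps(z')$ tends to $0$.

Finally, $Z_\eps(z)$ is the Wiener integral of a unit vector of $L^2(M)$. By \eqref{eq:local}, the part of this vector outside any fixed disc around $z$ has a norm tending to $0$ in probability. So the conditional correlation of $Z_\eps(z)$ and $Z_\eps(z')$ tends to $0$ in probability. The conditional covariance of $\log|Z_\eps(z)|$ and $\log|Z_\eps(z')|$ is a bounded continuous function of this correlation, and it vanishes at $0$. The conditional means are constant. Hence the covariance tends to $0$.
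\end{proof}

The Main Theorem is now fully proved.

\section{The symmetry in higher rank}\label{sec:rank}

We reduce Theorem \ref{thm:rank} to the Main Theorem, one simple root at a time. Two lemmas are needed. Both rely on the negative correlation of neighboring fields.

\subsection{Existence of the iterated integrals}

\begin{lemma}\label{lem:chain}
For fixed $z\in\C$ and $p<q$, the kernel of \eqref{eq:Gamma} is almost surely in $L^2(M_p\otimes\dots\otimes M_{q-1})$.
\end{lemma}

\begin{proof}
Let $\mathrm d:=e^{-K}\leq1$ be the chordal distance, so that $\mathrm d(y,\infty)=(1+|y|^2)^{-1/2}$. Up to a factor depending on $z$, the squared norm of the kernel is
$$S:=\int\frac{\prod_\alpha(1+|y_\alpha|^2)^{-2}M_\alpha(dy_\alpha)}{\mathrm d(z,y_{q-1})^2\,\mathrm d(y_{q-1},y_{q-2})^2\cdots\mathrm d(y_{p+1},y_p)^2\,\mathrm d(y_p,\infty)^2}.$$
Root the measures $M_p,\dots,M_{q-1}$ one after the other. This produces the factor $\prod_\alpha\mathrm d(y_\alpha,y_{\alpha+1})^{\gamma^2/2}$, and it shifts $X_\nu$ by $\frac\gamma2\sum_\alpha A_{\nu\alpha}K(y_\alpha,\cdot)$. The factor makes the inner links of the chain integrable. It remains to treat the two ends.

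For $j\geq1$, let $\xi_j$ be the average of $X_{q-1}$ on the circle of chordal radius $e^{-j}$ around $z$. Let $\xi_j'$ be the corresponding average of $X_p$ around $\infty$. Both have variance $j+O(1)$. So the event
$$\mathcal E_T:=\{\xi_j\leq T+\gamma j/4\ \text{ and }\ \xi'_j\leq T+\gamma j/4\ \text{ for all }j\}$$
has probability tending to $1$ as $T\to\infty$.

The average of $K(y,\cdot)$ on such a circle is at most $j+O(1)$ for all $y$. It equals $j+O(1)$ when $y$ is inside the circle. Only one of the rooted indices is a neighbor of $q-1$. So if $\mathrm d(z,y_{q-1})\leq e^{-j}$, the shift raises $\xi_j$ by at least $\gamma j/2-O(1)$. The same argument applies to $\xi'_j$ and $y_p$. Therefore, after the shift, the probability of $\mathcal E_T$ is
$$\ll_T\mathrm d(z,y_{q-1})^\kappa\,\mathrm d(y_p,\infty)^\kappa$$
for some $\kappa\in(0,\gamma^2/2)$.

It follows that $\E[S\,\mathbf 1_{\mathcal E_T}]$ is bounded by a multiple of an iterated convolution on the sphere of the integrable kernel $\mathrm d^{-2+\kappa}$, evaluated at $(z,\infty)$. This is finite because $z\neq\infty$.
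\end{proof}

\subsection{The chaos of a neighboring root}
Let $(\phi,G)$ be as in \eqref{eq:P}. Let $Y$ be an independent centered Gaussian field with covariance $\frac34K$, and put $\psi:=Y-\phi/2$. Fix $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\C)$, and write
$$J:=cG^*+d,\qquad\psi':=\psi+\frac2\gamma\log|J| .$$

\begin{lemma}\label{lem:neighbor}
The following holds almost everywhere. For $M_\psi$-almost every $y$, we have $G^*(y)=w+\lambda W(k_y)$ and $J(y)\neq0$. Moreover $M_{\psi'}=|J|^2M_\psi$.
\end{lemma}

\begin{proof}
Fix $(w,\lambda)$. Rooting $M_\psi$ at $y$ multiplies $M$ by $e^{-\gamma^2K(y,\cdot)/2}$. Rooting $M_\psi^\eps$ does the same, with $K$ mollified in its first variable. For $y$ in a compact set, these factors lie in $[0,1]$ and are bounded below on a fixed distant disc. So Lemma \ref{lem:basic} holds uniformly under all the rooted laws. This gives the first claim, since $W(k_y)$ has a density.

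Let $U:=\log|J|$. By \eqref{eq:basic}, under the rooted laws, $U(y')$ is bounded in $L^2$. Also $U(y')-U(y)\to0$ in probability as $y'\to y$. Both statements are uniform in $\eps$ and locally uniform in $y$. So $U_s(y)-U(y)\to0$ in $L^1$ as $s\to0$, with the same uniformity.

Let $f\geq0$ be continuous with compact support, and let $\tau(u):=\min(e^{2u},T)$. We claim that, in probability,
$$\int f\,\tau(U_\eps)\,dM_\psi^\eps\longrightarrow\int f\,\tau(U)\,dM_\psi .$$
Indeed, $\tau$ is Lipschitz. We may replace $U_\eps$ and $U$ by the continuous function $U_s$, with an error in $L^1$ that is small when $s$ and $\eps$ are small. For fixed $s$, the claim is the convergence of $M^\eps_\psi$.

Now $M^\eps_{\psi'}=e^{2U_\eps}M^\eps_\psi$. By the Main Theorem, the left side converges to $M_{\psi'}$ almost everywhere, along our fixed sequence. Letting $T\to\infty$ in the claim, we get $M_{\psi'}\geq|J|^2M_\psi$ almost everywhere.

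Since $g$ preserves $\bP$, we may apply this inequality to $g^{-1}$ at the point $g\cdot(\phi,G)$. There $J$ is replaced by $1/J$, because approximate limits commute with $g$. This gives $M_\psi\geq|J|^{-2}M_{\psi'}$, and equality follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}
\subsubsection*{The measure is $\sigma$-finite}
Write $\mathsf b=\mathsf n\mathsf t$, with $\mathsf n$ unitriangular and $\mathsf t$ diagonal. The left Haar measure is $d\mathsf n\,d\mathsf t$ times a positive character of $\mathsf t$. Take $f\in C_c^\infty(\C)$ with integral one, $T>0$, and a compact set $\mathcal K$ of unitriangular matrices. Consider the function
$$\mathbf 1\{|(\phi_\alpha,f)|\leq T\text{ for all }\alpha\}\cdot\mathrm{Leb}\{|z|<1:\Gamma(z)\in\mathcal K\}.$$
The integral of the second factor over $\mathsf n$ is $\pi$ times the Haar measure of $\mathcal K$. The first factor is then integrable in $\mathsf t$, by Gaussian tails. Almost everywhere, the function is positive for $T$ and $\mathcal K$ large enough. So $\bP_r$ is $\sigma$-finite.

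\subsubsection*{Reduction to one root}
Fix $\alpha$, and embed $SL_2(\C)$ in the rows and columns $\alpha,\alpha+1$. These subgroups generate $SL_r(\C)$, and \eqref{eq:action} is compatible with products. So it is enough to treat $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in this subgroup.

Let $\mathcal B$ be the upper triangular subgroup of this copy of $SL_2(\C)$. Let $\mathcal N$ be the group of upper triangular matrices of $SL_r(\C)$ whose diagonal block $(\alpha,\alpha+1)$ is scalar. The group $SL_2(\C)$ normalizes $\mathcal N$. It preserves the left Haar measure of $\mathcal N$, because it has no nontrivial character. The product map from $\mathcal N\rtimes\mathcal B$ onto the upper triangular group is two-to-one. Hence, up to a constant,
$$\bP_r=\int_{\mathcal N}\mathsf u_*\bQ\,d\mathsf u,\qquad\bQ:=\int_{\mathcal B}\mathsf b_*\P\,d\mathsf b ,$$
with left Haar measures. Since $g\mathsf u=(g\mathsf ug^{-1})g$, it suffices to prove that $g$ preserves $\bQ$.

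\subsubsection*{Integrating one noise}
The noises are conditionally independent. By Lemma \ref{lem:chain}, we may integrate $W_\alpha$ first in \eqref{eq:Gamma}. Put $G:=\Gamma_{\alpha,\alpha+1}$. Partial fractions give
$$\int\frac{W_\alpha(d\zeta)}{(y'-\zeta)(\zeta-y)}=\frac{G(y')-G(y)}{y'-y}.$$
The fields $Y_\nu:=X_\nu-\frac12A_{\alpha\nu}X_\alpha$, for $\nu\neq\alpha$, are independent of $(X_\alpha,G)$. The fields $Y_{\alpha\pm1}$ have covariance $\frac34K$. So Lemma \ref{lem:neighbor} allows us to read $G$ as $G^*$ at $M_{\alpha\pm1}$-almost every point.

Write $y=y_{\alpha-1}$ and $y'=y_{\alpha+1}$. In an entry $\Gamma_{pq}(z)$ with $p<q$, the noises $W_{\alpha-1},W_\alpha,W_{\alpha+1}$ enter only through the following expressions:
$$\renewcommand{\arraystretch}{2}
\begin{array}{c|ccc}
&q=\alpha&q=\alpha+1&q>\alpha+1\\\hline
p<\alpha&\dfrac{W_{\alpha-1}(dy)}{z-y}&\dfrac{G(z)-G(y)}{z-y}W_{\alpha-1}(dy)&\dfrac{G(y')-G(y)}{y'-y}W_{\alpha-1}(dy)W_{\alpha+1}(dy')\\
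p=\alpha&&G(z)&G(y')W_{\alpha+1}(dy')\\
p=\alpha+1&&&W_{\alpha+1}(dy')
\end{array}$$
The other entries do not involve these three noises. This expresses $\Gamma$ as a functional $\Gamma[G,W]$ of $G$ and of $W=(W_\nu)_{\nu\neq\alpha}$.

Now put $J:=cG^*+d$ and
$$G':=g\circ G,\qquad W'_{\alpha\pm1}:=J\,W_{\alpha\pm1},\qquad W'_\nu:=W_\nu\ \text{ for }|\nu-\alpha|>1 .$$
Let $\Gamma':=\Gamma[G',W']$, and denote columns by a single index. We use the identities
$$G'(y')-G'(y)=\frac{G(y')-G(y)}{J(y')J(y)},\qquad J(y)=J(z)-c\,(G(z)-G(y)).$$
Substituting them in the table gives
$$\Gamma'_q=g\Gamma_q\ \ (q\neq\alpha,\alpha+1),\q\qquad\Gamma'_{\alpha+1}=\frac{g\Gamma_{\alpha+1}}{J(z)},\qquad\Gamma'_\alpha=J(z)\,g\Gamma_\alpha-c\,g\Gamma_{\alpha+1}.$$
All the new kernels are linear combinations of the old ones, so they are square integrable. In matrix form,
\begin{equation}\label{eq:gauss}
g\,\Gamma(z)=\Gamma'(z)\begin{pmatrix}1/J(z)&0\\c&J(z)\end{pmatrix}.
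\end{equation}
This is the Gauss decomposition, with $t_\alpha=1/J$ and $t_{\alpha+1}=J$. So \eqref{eq:action} sends $\Gamma$ to $\Gamma'$, and it sends $\phi_\nu$ to $\phi_\nu':=\phi_\nu-\frac2\gamma A_{\alpha\nu}\log|J|$.

\subsubsection*{Conclusion}
Apply this computation first to $\mathsf b\in\mathcal B$, for which $J$ is constant. It shows that, up to a constant factor, $\bQ$ has the following description.
\begin{enumerate}
\item The pair $(\phi_\alpha,G)$ has law $\bP$. The family $(Y_\nu)$ is independent of it, and $\phi_\nu=Y_\nu+\frac12A_{\alpha\nu}\phi_\alpha$ for $\nu\neq\alpha$.
\item Given these, the $W_\nu$ for $\nu\neq\alpha$ are independent white noises with intensities $M_{\phi_\nu}$, and $\Gamma=\Gamma[G,W]$.
\end{enumerate}
Now apply $g$. The fields $Y_\nu$ do not change. By the Main Theorem, $(\phi'_\alpha,G')$ has law $\bP$, so (1) is preserved. The function $J$ is determined by the data in (1). Given these data, $W'_{\alpha\pm1}$ is therefore a white noise with intensity $|J|^2M_{\phi_{\alpha\pm1}}$, independent of the other noises. By Lemma \ref{lem:neighbor}, this intensity is $M_{\phi'_{\alpha\pm1}}$. Together with \eqref{eq:gauss}, this shows that (2) is preserved. Hence $g_*\bQ=\bQ$, and the theorem is proved. \qed

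\begin{thebibliography}{GKR25}

\bibitem[Bav26]{Bav26} G.~Baverez. Non-Abelian multiplicative chaos on the circle. arXiv:2607.18824, 2026.

\bibitem[Ber17]{B17} N.~Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.}, 22, 2017.

\bibitem[BP]{BP} N.~Berestycki and E.~Powell. \emph{Gaussian free field and Liouville quantum gravity}. Cambridge Studies in Advanced Mathematics, vol.~220.

\bibitem[BSS23]{BSS23} N.~Berestycki, S.~Sheffield and X.~Sun. Equivalence of Liouville measure and Gaussian free field. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 59, 2023.

\bibitem[BBO05]{BBO05} P.~Biane, P.~Bougerol and N.~O'Connell. Littelmann paths and Brownian paths. \emph{Duke Math. J.}, 130, 2005.

\bibitem[CRV23]{CRV23} B.~Cercl\'e, R.~Rhodes and V.~Vargas. Probabilistic construction of Toda conformal field theories. \emph{Ann. H. Lebesgue}, 6, 2023.

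\bibitem[Chh13]{Chh13} R.~Chhaibi. \emph{Littelmann path model for geometric crystals, Whittaker functions on Lie groups and Brownian motion}. PhD thesis, arXiv:1302.0902, 2013.

\bibitem[CN19]{CN19} R.~Chhaibi and J.~Najnudel. On the circle, Gaussian Multiplicative Chaos and Beta Ensembles match exactly. arXiv:1904.00578, 2019.

\bibitem[DS11]{DS11} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.}, 185, 2011.

\bibitem[FF90]{FF90} B.~Feigin and E.~Frenkel. Affine Kac--Moody algebras and semi-infinite flag manifolds. \emph{Comm. Math. Phys.}, 128, 1990.

\bibitem[Gaw91]{Gaw91} K.~Gaw\k{e}dzki. Non-compact WZW conformal field theories. arXiv:hep-th/9110076, 1991.

\bibitem[GK89]{GK89} K.~Gaw\k{e}dzki and A.~Kupiainen. Coset construction from functional integrals. \emph{Nuclear Phys. B}, 320, 1989.

\bibitem[GKR25]{GKR25} C.~Guillarmou, A.~Kupiainen and R.~Rhodes. Probabilistic construction of the $\mathbb H^3$-Wess--Zumino--Witten conformal field theory and correspondence with Liouville theory. Preprint, 2025.

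\bibitem[Kah85]{Kah85} J.-P.~Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec}, 9, 1985.

\bibitem[KN04]{KN04} R.~Killip and I.~Nenciu. Matrix models for circular ensembles. \emph{Int. Math. Res. Not.}, no.~50, 2004.

\bibitem[KZ84]{KZ84} V.~G.~Knizhnik and A.~B.~Zamolodchikov. Current algebra and Wess--Zumino model in two dimensions. \emph{Nuclear Phys. B}, 247, 1984.

\bibitem[KRV19]{KRV19} A.~Kupiainen, R.~Rhodes and V.~Vargas. Local conformal structure of Liouville quantum gravity. \emph{Comm. Math. Phys.}, 371, 2019.

\bibitem[LN24]{LN24} G.~Lambert and J.~Najnudel. Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E. arXiv:2407.19817, 2024.

\bibitem[MY01]{MY01} H.~Matsumoto and M.~Yor. A relationship between Brownian motions with opposite drifts via certain enlargements of the Brownian filtration. \emph{Osaka J. Math.}, 38, 2001.

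\bibitem[RV14]{RV14} R.~Rhodes and V.~Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.}, 11, 2014.

\bibitem[RT05]{RT05} S.~Ribault and J.~Teschner. $H_3^+$-WZNW correlators from Liouville theory. \emph{J. High Energy Phys.}, 2005(06):014.

\bibitem[Sim05]{Sim05} B.~Simon. \emph{Orthogonal polynomials on the unit circle, Part 1}. American Mathematical Society, 2005.

\bibitem[Wak86]{Wak86} M.~Wakimoto. Fock representations of the affine Lie algebra $A_1^{(1)}$. \emph{Comm. Math. Phys.}, 104, 1986.

\end{thebibliography}

\end{document}
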